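\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}

\title{Generic supercooled freezing has isolated singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for generic initial data the supercooled Stefan problem in $\R^n$, in its obstacle formulation, has finitely many singular points in each compact region of space-time, and at most one at any given time. In particular, generically no open set freezes instantaneously, and a bounded drop disappears at a single point. This holds in every dimension, and it suffices to perturb the initial data in an arbitrarily small ball. The perturbations are carried past earlier singularities by a backwards uniqueness theorem that makes no assumption on the singular set.
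\end{abstract}

\maketitle

\section{Introduction}
The supercooled Stefan problem describes a liquid which is $\theta\geq0$ degrees below its freezing point. The function $\theta$ solves the heat equation in the liquid, vanishes on the interface, and the ice advances with normal speed $|\nabla\theta|$. Integrating in time leads to the obstacle problem
\begin{equation}\label{eq:main}
\partial_tu-\Delta u=-\chi_{\{u>0\}},\qquad u\geq0,\qquad \theta=-\partial_tu\geq0,
\end{equation}
which we study on $\R^n\times(0,\infty)$. The liquid is $\Omega=\{u>0\}$. Its time slices $\Omega_t$ decrease, so $\Omega=\{t<s(x)\}$ for a function $s$ called the freezing time. This formulation goes back to DiBenedetto--Friedman~\cite{DF84}. The same equation describes the consumption of oxygen in tissue~\cite{CG72}, and arises in optimal Skorokhod embedding~\cite{KK24}. (The one-dimensional physical solutions of \cite{DNS22} are defined by a different rule at blow-up times, and we do not consider them.)

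Supercooled freezing is very unstable~\cite{MS63}. Ice can nucleate inside the liquid, fronts can collide, and the liquid can break into drops which later vanish. By Caffarelli~\cite{Caf77} and Caffarelli--Petrosyan--Shahgholian~\cite{CPS04}, the interface is smooth outside a closed singular set $\Sigma$. The closest work to ours is that of Engelstein--Kim--Munoz~\cite{EKM25}. They showed that $s$ is $C^1$, that $\Sigma$ corresponds to its critical points, and that $\Sigma$ has parabolic dimension at most $n-1$ apart from a jump component, which can be large in a time slice. Radial solutions show that a whole sphere can be singular at one time.

It is natural to ask whether large singular sets survive a perturbation of the data. For the elliptic obstacle problem, Schaeffer~\cite{Sch74} conjectured that generically there are no singular points. For monotone families this was proved by Monneau~\cite{Mon03} when $n=2$, by Figalli--Ros-Oton--Serra~\cite{FRS20} when $n\leq4$, and by Kim~\cite{Kim26} when $n=5$. For the melting problem, Figalli--Ros-Oton--Serra~\cite{FRS24} bounded the dimension of $\Sigma$, and showed that in $\R^3$ almost every time is regular; see also Mart\'inez--Ros-Oton~\cite{MR26}. In \eqref{eq:main} singularities cannot be avoided altogether, since a bounded drop has to disappear. The best one can hope for is that generically they are isolated. As far as we know, no generic improvement on the bounds of \cite{EKM25} was available.

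The corresponding conjecture of Ilmanen for mean curvature flow was recently proved, for surfaces in $\R^3$ and for mean convex hypersurfaces, by Daniels-Holgate, Hershkovits and Sz\'ekelyhidi~\cite{DHS26}. Their key idea is that backwards uniqueness for the conjugate linearized equation, through singular times, lets one influence a late singularity from the initial time. We use this idea to answer the question for \eqref{eq:main}.

\bigskip

To state the result, call $u_0\geq0$ \emph{admissible} if $D^2u_0\in L^\infty(\R^n)$, the set $\Omega_0=\{u_0>0\}$ is connected, and $\theta_0=1-\Delta u_0$ is continuous and positive in $\Omega_0$. This includes both bounded drops and crystals growing in an infinite bath. Fix a closed ball $B\subset\Omega_0$. Let $\mathcal U$ be the set of smooth functions $\varphi$ supported in $B$ such that $u_0+\varphi>0$ and $\theta_0-\Delta\varphi>0$ on $B$, with the $C^\infty$ topology. A singular point is \emph{non-degenerate} if no space-time directional derivative of $u$ vanishes there to order $3/2$; see Definition~\ref{defn:nondeg}.

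\begin{theorem}\label{thm:main}
Let $n\geq1$, let $u_0$ be admissible, and let $K\subset\R^n\times(0,\infty)$ be compact. For an open and dense set of $\varphi\in\mathcal U$, the solution of \eqref{eq:main} with initial condition $u_0+\varphi$ has only finitely many singular points in $K$. They are all non-degenerate, and they occur at distinct times.
\end{theorem}

\begin{cor}\label{cor:main}
For a residual set of $\varphi\in\mathcal U$, the singular set is locally finite in $\R^n\times(0,\infty)$, and on $\{0<s<\infty\}$ the freezing time is smooth, without critical points, away from the corresponding points of $\R^n$. If $u_0$ has compact support, then the last of the liquid disappears at a single point.
\end{cor}

\subsection*{Outline of the proof}
At a singular point $u$ is asymptotic to a quadratic polynomial. We first show that this polynomial never vanishes on a static hyperplane. Consequently the ice is too thin to be seen by the linearized equation at small scales, and the unstable modes are the $n+1$ affine functions. Two nearby solutions which are both singular at the origin cannot differ by such a mode.

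Suppose that an $N$-parameter family of initial data excites all of these modes. Then the pairs (singular point, parameter) lie on a Lipschitz graph of codimension $n+1$ in $\R^{n+1}\times\R^N$, and the area formula finishes the proof. Perturbing by linear modes and then counting dimensions is an idea of Sz\'ekelyhidi~\cite{Sz26,Sz26b}, also used in \cite{DHS26}. Here we treat translations as additional parameters, which makes normal forms for the singularities unnecessary.

The difficulty is to excite the modes. Before the time in question, the liquid may have passed through infinitely many singularities and broken into many drops. By duality, what we need is the following. The boundary condition in it is imposed by penalization; see Section~\ref{sec:backwards}.

\begin{theorem}\label{thm:backwards}
Let $u$ solve \eqref{eq:main} with admissible initial data, let $t_1>0$, and let $\zeta\in L^2(\Omega_{t_1})$. Suppose that $\xi$ solves the conjugate linearized equation
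\[
(\partial_t+\Delta)\xi=0\ \text{ in }\Omega,\qquad \xi=0\ \text{ outside }\Omega,\qquad \xi(\cdot,t_1)=\zeta,
\]
for $t\in[0,t_1)$. If $\xi(\cdot,0)$ vanishes on a ball in $\Omega_0$, then $\zeta=0$.
\end{theorem}

Up to the first singular time, this use of backwards uniqueness goes back to Herrero--Vel\'azquez~\cite{HV92}. In \cite{DHS26} it is extended across non-degenerate singularities by Carleman estimates, and the singularities are then treated in order of time. In our setting the retreat of the liquid gives the change of the operator a favorable sign. The logarithmic convexity method of Agmon--Nirenberg~\cite{AN67} then crosses arbitrary singularities, and no induction on time is needed.

\subsection*{AI Disclosure}
This article, including its proofs, was produced by an AI system.

\section{Preliminaries}
All solutions below have initial data $u_0+\varphi$, with $\varphi$ in a $C^2$-bounded subset of $\mathcal U$. Constants may depend on this subset. We use the standard existence, uniqueness and comparison results for the obstacle problem~\cite{Fri82}, in the class of functions of quadratic growth. The difference $v$ of two solutions has subcaloric modulus, so
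\begin{equation}\label{eq:dom}
|v(\cdot,t)|\leq e^{(t-t')\Delta}|v(\cdot,t')|\qquad\text{for }t'<t.
\end{equation}

\subsection{Penalization}
Fix a smooth, concave, nondecreasing function $f$ with $f(z)=z$ for $z\leq\frac12$ and $f(z)=1$ for $z\geq2$. Set $f_\eps(z)=f(z/\eps)$, and let $u^\eps$ solve
\[
\partial_tu^\eps=\Delta u^\eps-f_\eps(u^\eps),\qquad u^\eps(\cdot,0)=u(\cdot,0)+2\eps.
\]
The linearization of this equation is $\partial_tv=\Delta v-V^\eps v$, where $V^\eps=f_\eps'(u^\eps)\geq0$.

\begin{lemma}\label{lem:penal}
The following hold.
\begin{enumerate}
\item $u\leq u^\eps\leq u+2\eps$.
\item $\partial_tu^\eps\leq0$ and $\partial_tV^\eps\geq0$.
\item At each point, $u^\eps$ and $u$ are convex functions of the initial data.
\item $|D^2u|+|\partial_tu|\leq C$, and $\theta>0$ in $\Omega$.
\item On each compact subset of $\{u>0\}\subset\R^n\times[0,\infty)$ we have $V^\eps=0$ for small $\eps$. On $\{u=0\}$ we have $V^\eps\to\infty$ locally in measure.
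\end{enumerate}
\end{lemma}
\begin{proof}
The functions $u$ and $u+2\eps$ are a subsolution and a supersolution of the penalized equation, which gives (1). Since $\Delta u(\cdot,0)\leq1$, the function $u^\eps(\cdot,0)$ is a stationary supersolution, while $u^\eps(\cdot,0)-Ct$ is a subsolution. Comparing time translates gives $-C\leq\partial_tu^\eps\leq0$, and (2) follows because $f$ is concave. Concavity also makes convex combinations of solutions into supersolutions, which gives (3).

Applying (3) to spatial translates gives $D^2u\geq-C$. As $\Delta u\leq1$, the Hessian is bounded. The function $\theta\geq0$ is caloric in $\Omega$ and positive on $\Omega_0\times\{0\}$. Every point of $\Omega$ is joined to that set by a vertical segment in $\Omega$, so $\theta>0$ by the strong maximum principle.

The first claim in (5) follows from (1). For the second, $f_\eps(u^\eps)=(\Delta-\partial_t)u^\eps$ converges weakly-$*$ to $\chi_{\{u>0\}}$. Being nonnegative, it tends to zero in $L^1$ on bounded subsets of $\{u=0\}$. Where it is less than $\frac12$ we have $V^\eps=1/\eps$.
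\end{proof}

\subsection{Blow-ups}
Let $d\gamma=(4\pi)^{-n/2}e^{-|y|^2/4}dy$, and write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and inner product of $L^2(\gamma)$. For $X=(x_0,t_0)$ with $t_0>0$, set
\[
\|v\|_{X,r}=\|v(x_0+r\,\cdot\,,t_0-r^2)\|.
\]
If $u(X)=0$, the rescaled solution $U(y,\tau)=e^\tau u(x_0+e^{-\tau/2}y,t_0-e^{-\tau})$ satisfies
\[
\partial_\tau U=LU-\chi_{\{U>0\}},\qquad L=\Delta-\tfrac12y\cdot\nabla+1.
\]
The eigenfunctions of $L$ are the Hermite polynomials, and those of degree $k$ have eigenvalue $1-k/2$. Weiss's energy~\cite{Wei99},
\[
\mathcal E(U)=\int\big(|\nabla U|^2-U^2+2U\big)\,d\gamma,
\]
satisfies $\frac{d}{d\tau}\mathcal E=-2\|\partial_\tau U\|^2$. Let $\mathcal P$ be the set of polynomials
\[
p(y)=m+\tfrac12y\cdot Ay,\qquad m\geq0,\quad A\geq0,\quad m+\tr A=1.
\]
They satisfy $Lp=1$ and $\mathcal E(p)=1$. We use the following result of \cite{CPS04}; see also \cite{Caf77}.

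\begin{theorem}\label{thm:CPS}
At a point $X\in\partial\Omega$ with $t_0>0$, every subsequential limit of $U$ as $\tau\to\infty$ is either $\frac12(y\cdot e)_+^2$ with $|e|=1$, which has energy $\frac12$, or an element of $\mathcal P$. In the first case $\partial\Omega$ is, near $X$ and after a rotation, a smooth graph $x_n=g(x',t)$.
\end{theorem}

The singular set $\Sigma(u)$ consists of the points of the second kind. Equivalently, $u(X)=0$ and $\mathcal E(U(\tau))\geq1$ for all $\tau$. This condition is preserved under convergence of the pair $(X,\varphi)$. At the remaining points of $\partial\Omega$, the Hopf lemma for $\theta$ shows that the front has nonzero speed, so $s$ is smooth and $\nabla s\neq0$.

We next recall the monotonicity formulas of Monneau and Almgren type; see \cite{Mon03,LM15} and \cite{FS19,FRS24}. Let $X\in\Sigma(u)$ and $p\in\mathcal P$, and put
\[
W=U-p,\qquad H=\|W\|^2,\qquad D=-\langle LW,W\rangle,\qquad I=\int_{\{U=0\}}p\,d\gamma.
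\]
Then $\partial_\tau W=LW+\chi_{\{U=0\}}$ and $D=\mathcal E(U)-1\geq0$. Hence
\begin{equation}\label{eq:monneau}
H'=-2(D+I)\leq0,\qquad D'=-2\|\partial_\tau W\|^2.
\end{equation}
In particular $U$ has a unique limit $p_X\in\mathcal P$. Where $H>0$, the quotient $\mathcal N=D/H$ satisfies
\begin{equation}\label{eq:almgren}
-\tfrac12\mathcal N'=\frac{\|\partial_\tau W+\mathcal NW\|^2+\mathcal NI}{H}\geq0.
\end{equation}

\subsection{Non-degenerate singularities}
A \emph{Jacobi field} of $u$ is a function $v$, of at most linear growth in $x$, which is caloric in $\Omega$, vanishes outside $\Omega$, and satisfies \eqref{eq:dom}. It is enough to check \eqref{eq:dom} for almost all $t',t$. Indeed, since $\Omega$ is open and its slices decrease, such a $v$ is right continuous in $t$ at every point.

For $Y\in\R^{n+1}$, let $\partial_Yu$ denote the space-time directional derivative in $\Omega$, extended by zero. It is the almost everywhere limit of difference quotients, so it is a Jacobi field.

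\begin{defn}\label{defn:nondeg}
A Jacobi field $v$ is \emph{stable} at $X\in\Sigma(u)$ if $\|v\|_{X,r}=O(r^{3/2})$ as $r\to0$. The point $X$ is \emph{non-degenerate} if $\partial_Yu$ is not stable at $X$ for any $Y\neq0$.
\end{defn}

\section{Geometry of the solution near a singularity}

\subsection{There are no flat sheets of ice}
In the melting problem two fronts can touch across a thin sheet of ice, and the linearized equation feels this sheet at all scales. We show that this does not happen in \eqref{eq:main}. The second blow-up in the proof follows \cite{FS19,FRS24}. The exclusion of frequencies between $2$ and $3$ is a parabolic version of an argument of Franceschini--Savin~\cite{FrS24}.

\begin{prop}\label{prop:nosheet}
For every $X\in\Sigma(u)$, the set $\{p_X=0\}$ is empty or a linear subspace of codimension at least two.
\end{prop}
\begin{proof}
Otherwise, after a translation and a rotation, $X=(0,0)$ and $p=p_X=\frac12y_n^2$. We have $H>0$ for all $\tau$, since otherwise $W$ would vanish from some time on, contradicting $\theta>0$. By \eqref{eq:almgren}, $\mathcal N$ decreases to a limit $\nu\geq0$, and $\|\partial_\tau W+\mathcal NW\|^2/H$ is integrable. The embedding $H^1(\gamma)\subset L^2(\gamma)$ is compact. So along a sequence $\tau_j\to\infty$,
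\[
H(\tau_j)^{-1/2}\,W(\cdot,\tau_j+\tau)\to e^{-\nu\tau}q,\qquad\|q\|=1,
\]
strongly in $L^2(\gamma)$ and weakly in $H^1(\gamma)$, locally uniformly in $\tau$. The equation for $W$ shows that $\mu=-(L+\nu)q$ is a nonnegative measure supported on $\{y_n=0\}$. The trace of $q$ on this hyperplane is nonnegative, since $W=U$ there.

Let $\lambda=2+2\nu$. For $z\geq0$ define
\[
q_e(y',z)=q(y',z)+q(y',-z),\qquad g(z)=\int q_e(y',z)\,d\gamma(y').
\]
Then $g''-\frac z2g'+\frac\lambda2g=0$ and $g(0)\geq0$. Also $g'(0)\leq0$, with equality only if $\mu=0$. As $g$ is square integrable for the Gaussian weight, it is a multiple of the Hermite function $\mathsf H_\lambda(z/2)$, for which (see \cite[Chapter 10]{Leb72})
\[
\mathsf H_\lambda(0)=\frac{2^\lambda\sqrt\pi}{\Gamma(\frac{1-\lambda}2)},\qquad
\mathsf H_\lambda'(0)=-\frac{2^{\lambda+1}\sqrt\pi}{\Gamma(-\frac\lambda2)}.
\]

\emph{Case 1: $2\leq\lambda<3$.} Here $\mathsf H_\lambda(0)<0$ and $\mathsf H'_\lambda(0)\leq0$. So $g(0)\geq0$ forces $g'(0)\geq0$, and hence $\mu=0$. Thus $q$ is an eigenfunction of $L$. It follows that $\lambda=2$ and $q=\frac12y\cdot My-\tr M$ for a symmetric matrix $M$. The sign of $q$ on $\{y_n=0\}$ gives $\tr M\leq0$, and $M_{ii}\geq0$ for $i<n$.

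For any $p'\in\mathcal P$, \eqref{eq:monneau} gives $\|U-p'\|\geq\|p-p'\|$. Expanding, dividing by $\|W\|$ and passing to the limit, we get $\langle q,p'-p\rangle\leq0$. This says that $\tr(MA')\leq M_{nn}$ whenever $A'\geq0$ and $\tr A'\leq1$. Taking $A'=0$ gives $M_{nn}\geq0$, so the diagonal of $M$ vanishes. Taking $A'=e\otimes e$ then gives $M\leq0$. Hence $M=0$, contradicting $\|q\|=1$.

\emph{Case 2: $\lambda\geq3$.} Now \eqref{eq:monneau} gives $H\leq Ce^{-\tau}$. By \eqref{eq:dom} we get $|u-\frac12x_n^2|\leq Cr^3$ in $Q_r=B_r\times(-r^2,0]$. Let $r_k=2^{-k}r_0$, with $r_0$ small, and $d_k=C_0r_k^{3/2}$. For a suitable $C_0$,
\[
\overline{Q_{2r_k}}\cap\{|x_n|\geq d_k\}\subset\Omega.
\]
We claim that $\theta\geq c_k(x_n-d_k)$ in $Q_{r_k}$, with $\inf_kc_k>0$. Some $c_0>0$ works because $\theta>0$ in $\Omega$. Given the bound for $k$, the function $\theta-c_k(x_n-d_{k+1})$ is caloric in $Q_{r_k}\cap\{x_n>d_{k+1}\}$. It is at least $-c_kd_k$ there, and it is nonnegative on the flat part of the boundary. By the boundary Lipschitz estimate for the heat equation, we can take $c_{k+1}=c_k(1-Cd_k/r_k)$. Since $\sum d_k/r_k<\infty$, the claim follows.

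The function $\hat q(x,t)=(-t)^{\lambda/2}q(x/\sqrt{-t})$ is the limit of the rescalings of $u-\frac12x_n^2$. The claim and the bound $H\leq Ce^{-\tau}$ give $\partial_t\hat q\leq-c\,(x_n)_+$ near the origin. By homogeneity this forces $\lambda=3$. Then $g(0)=0$, so $q$ vanishes on $\{y_n=0\}$, and the odd extension of $q_e$ is a Hermite polynomial of degree three. Therefore
\[
\hat q(x',x_n,t)+\hat q(x',-x_n,t)=\alpha\,tx_n+P(x)\qquad\text{for }x_n>0,
\]
where $P$ is a homogeneous cubic and $\alpha<0$. At $(0,-1)$ the $x_n$-derivative of this function is $-\alpha>0$. But on $\{x_n=0,\,t=-1\}$ this derivative is the density of $-\mu\leq0$, a contradiction.
\end{proof}

\subsection{Growth of differences}
The next lemma is a three annulus lemma in the sense of Simon~\cite{Sim85}.

\begin{lemma}\label{lem:annulus}
Let $p\in\mathcal P$ satisfy the conclusion of Proposition~\ref{prop:nosheet}. There is a $\delta>0$ with the following property. Let $U,U'$ be rescaled solutions with $\|U-p\|,\|U'-p\|\leq\delta$ for $\tau\geq\tau_0$. Suppose that $Z(\tau)\in L^2(\gamma)$ solves $\partial_\tau Z=LZ$ on $\{U>0,\,U'>0\}$, and that
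\begin{equation}\label{eq:domZ}
|Z(\tau)|\leq e^{(\tau-\tau')L}|Z(\tau')|\qquad\text{for }\tau_0\leq\tau'<\tau.
\end{equation}
Then for all $\tau\geq\tau_0$:
\begin{enumerate}
\item If $\|Z(\tau+1)\|\geq e^{1/4}\|Z(\tau)\|$, then $\|Z(\tau+2)\|\geq e^{1/4+\delta}\|Z(\tau+1)\|$.
\item If $\|Z(\tau)-\ell\|\leq\delta\|\ell\|$ for an affine function $\ell$, then $\|Z(\tau+1)\|\geq e^{1/4}\|Z(\tau)\|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider counterexamples with $\delta_j\to0$, and translate so that $\tau=0$. For (1) normalize $\|Z_j(1)\|=1$, and for (2) normalize $\|\ell_j\|=1$. In both cases $\|Z_j(0)\|$ is bounded.

By \eqref{eq:domZ}, the $Z_j$ are locally bounded for $\tau>0$. By hypercontractivity, for each $\tau>0$ they are bounded in $L^\beta(\gamma)$ for some $\beta>2$. By Lemma~\ref{lem:penal}(4), $U_j$ and $U'_j$ converge to $p$ locally uniformly. So a subsequence of the $Z_j$ converges smoothly away from $\{p=0\}$, and in $L^2(\gamma)$ for each $\tau>0$. The limit $Z$ is locally bounded, and $\{p=0\}$ has codimension at least two, so $\partial_\tau Z=LZ$ everywhere. Expanding in Hermite polynomials,
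\[
e^{-(\tau-1)/2}\|Z(\tau)\|^2=\sum_k z_k^2\,e^{(3/2-k)(\tau-1)}.
\]
No exponent $3/2-k$ vanishes, so this function of $\tau$ is strictly convex unless $Z=0$.

In case (1) it equals $1$ at $\tau=1$ and is at most $1$ at $\tau=2$. Its limit at $\tau=0$ is at most $1$, by \eqref{eq:domZ}. This is impossible.

In case (2) we may assume $\ell_j\to\ell$. Testing the equation against functions supported in $\{p>0\}$ shows that the initial value of $Z$ is $\ell$. Then $\|Z(1)\|\geq e^{1/2}$, whereas $\|Z_j(1)\|\leq e^{1/4}+o(1)$.
\end{proof}

\begin{prop}\label{prop:growth}
Let $X\in\Sigma(u)$, where $u$ has data $u_0+\varphi$. There are $\delta,r_0,C>0$ such that the following hold for $r\leq r_0$. Here $(X',\varphi')$ and $(X'',\varphi'')$ are sufficiently close to $(X,\varphi)$, and $X',X''$ are singular points of the corresponding solutions $u',u''$.
\begin{enumerate}
\item $\|u'(X'+\cdot)-u''(X''+\cdot)\|_{0,r}\leq Cr^{3/2}\big(|X'-X''|+\sup|\varphi'-\varphi''|\big)$.
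\item If a Jacobi field $v$ of $u'$ is stable at $X'$, then $\|v\|_{X',r}\leq Cr^{3/2}\|v\|_{X',r_0}$.
\item If a Jacobi field $v$ of $u$ satisfies $\|v(x_0+r\,\cdot\,,t_0-r^2)-\ell\|\leq\delta\|\ell\|$ for an affine function $\ell\neq0$, then $v$ is not stable at $X$.
\end{enumerate}
\end{prop}
\begin{proof}
Take $\delta$ from Lemma~\ref{lem:annulus} with $p=p_X$. Choose $\tau_0$ with $\|U(\tau_0)-p\|<\delta$, and set $r_0=e^{-\tau_0/2}$. The same inequality holds for the rescalings $U',U''$ at nearby singular points. By \eqref{eq:monneau} it persists for all $\tau\geq\tau_0$.

Let $Z$ be as in Lemma~\ref{lem:annulus}. If its norm is nonzero and increases by a factor of at least $e^{1/4}$ over one unit of time, then $e^{-\tau/4}\|Z(\tau)\|$ is unbounded. If this never happens, then $\|Z(\tau)\|\leq e\cdot e^{(\tau-\tau_0)/4}\|Z(\tau_0)\|$. The difference $Z=U'-U''$ has bounded norm, so it falls under the second alternative. With \eqref{eq:dom} and Lemma~\ref{lem:penal}(4) this gives (1). The rescaling of a Jacobi field satisfies $e^{-\tau/4}\|Z(\tau)\|=r^{-3/2}\|v\|_{X',r}$, where $r=e^{-\tau/2}$. So the same alternative gives (2) and, by Lemma~\ref{lem:annulus}(2), also (3).
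\end{proof}

\begin{cor}\label{cor:closed}
Let $\varphi_j\to\varphi$, with solutions $u_j$ and $u$, and let $X_j\in\Sigma(u_j)$ converge to $X\in\R^n\times(0,\infty)$. Suppose that each $X_j$ is degenerate, or that there are $X_j'\in\Sigma(u_j)\setminus\{X_j\}$ with $X_j'\to X$. Then $X$ is degenerate. In particular, non-degenerate singular points are isolated.
\end{cor}
\begin{proof}
In the first case let $v_j=\partial_{Y_j}u_j(X_j+\cdot)$, where $|Y_j|=1$ and $\partial_{Y_j}u_j$ is stable at $X_j$. In the second let
\[
v_j=\frac{u_j(X_j'+\cdot)-u_j(X_j+\cdot)}{|X_j'-X_j|}.
\]
By Proposition~\ref{prop:growth}, $\|v_j\|_{0,r}\leq Cr^{3/2}$ uniformly in $j$. Since $u_j\to u$ smoothly inside $\Omega$, a subsequence converges in $\Omega-X$ to $\partial_Yu(X+\cdot)$, with $|Y|=1$. By Fatou's lemma, $\partial_Yu$ is stable at $X$.
\end{proof}

\section{Finding good initial perturbations}
Fix $\varphi^0\in\mathcal U$ and a neighborhood of it in $\mathcal U$. Choose smooth functions $\varphi_k$, supported in $B$, whose span is dense in $L^2(B)$. Take them so small that
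\[
\varphi^a=\varphi^0+\sum_ka_k\varphi_k
\]
converges in $C^\infty$, uniformly in $a$, and lies in the given neighborhood whenever all $|a_k|\leq2$. Let $u^a$ be the corresponding solution and $\Omega^a=\{u^a>0\}$. We give $\mathcal A=[-1,1]^{\mathbb N}$ the product topology and the product of the uniform probability measures.

\subsection{The linearized solution operator}
Call $a\in\mathcal A$ \emph{good} if for every $k$ the derivative $\partial_{a_k}u^a(x,t)$ exists at almost every $(x,t)$. By convexity and Fubini's theorem, almost every $a$ is good.

Let $a$ be good. Inside $\Omega^a$ the difference quotients in $a_k$ are bounded and caloric, so they converge locally uniformly. Outside $\Omega^a$ the derivative is zero wherever it exists, because $u^a\geq0$. We obtain Jacobi fields
\[
v_k^a=\partial_{a_k}u^a,\qquad |v^a_k(\cdot,t)|\leq e^{t\Delta}|\varphi_k|.
\]
We will use the following elementary property of convex functions.
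\begin{itemize}
\item[$(*)$] Let $g_j\to g$ be convex functions near $0\in\R$, with $g$ differentiable at $0$. Then the difference quotients of $g_j$ over intervals shrinking to $0$ converge to $g'(0)$. So do the derivatives $g_j'(0)$, if they exist.
\end{itemize}

\begin{prop}\label{prop:dense}
If $a$ is good and $t_1>0$, then the functions $v_k^a(\cdot,t_1)$ span a dense subspace of $L^2(\Omega^a_{t_1})$.
\end{prop}
\begin{proof}
Suppose that $\zeta\in L^2(\Omega^a_{t_1})$ is orthogonal to all of them. Let $v_k^\eps$ be the derivative in $a_k$ of the penalized solution. By $(*)$ and interior estimates, $v_k^\eps\to v_k^a$ locally uniformly in $\Omega^a$. Also $|v_k^\eps|\leq e^{t\Delta}|\varphi_k|$. Let $\xi^\eps\to\xi$ be the conjugate solutions with final value $\zeta$ constructed in Section~\ref{sec:backwards}. The integral $\int v_k^\eps\xi^\eps\,dx$ is independent of time. Letting $\eps\to0$,
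\[
\int\varphi_k\,\xi(\cdot,0)\,dx=\int v_k^a(\cdot,t_1)\,\zeta\,dx=0\qquad\text{for all }k.
\]
So $\xi(\cdot,0)=0$ on $B$, and Theorem~\ref{thm:backwards} gives $\zeta=0$.
\end{proof}

\begin{prop}\label{prop:control}
Let $a$ be good, and let $X_1,\ldots,X_l\in\Sigma(u^a)$ be distinct points at the same time $t_0$. Then for some $N$ there is a subspace $E\subset\R^N$ of dimension $l(n+1)$ such that, for every $b\in E\setminus\{0\}$, the Jacobi field $\sum b_kv_k^a$ fails to be stable at one of the $X_i$.
\end{prop}
\begin{proof}
Write $X_i=(x_i,t_0)$, and let $\delta$ be the smallest of the constants given by Proposition~\ref{prop:growth} at these points. To affine functions $\ell_1,\ldots,\ell_l$ associate
\[
h(x)=\chi_{\Omega^a_{t_0-r^2}}(x)\sum_i\ell_i\Big(\frac{x-x_i}{r}\Big)\chi_{B_{\sqrt r}(x_i)}(x).
\]
Each $p_{X_i}$ is positive almost everywhere. So if $r$ is small, then for every $i$ and every choice of the $\ell_j$,
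\[
\|h(x_i+r\,\cdot\,)-\ell_i\|\leq\tfrac\delta2\max_j\|\ell_j\|.
\]
Fix such an $r$, and apply Proposition~\ref{prop:dense} to a basis of the space of these functions $h$. We get a linear map $(\ell_j)\mapsto b\in\R^N$ such that $\sum b_kv_k^a(\cdot,t_0-r^2)$ satisfies the same inequality with $\delta$ in place of $\delta/2$. For a nonzero tuple $(\ell_j)$, apply Proposition~\ref{prop:growth}(3) at an index $i$ where $\|\ell_i\|$ is largest. This shows that the map is injective, and that its image $E$ has the required property.
\end{proof}

\subsection{Perturbing away degenerate singularities}
Let $S=\{(X,a):a\in\mathcal A,\ X\in\Sigma(u^a)\}$, and fix $N$. A \emph{slice} of $S$ is a subset obtained by fixing the coordinates $a_k$ with $k>N$. We view it as a subset of $\R^{n+1}\times\R^N$. We call $z=(X,a)\in S$ good if $a$ is good, and in this case we define the linear space
\[
T_z=\Big\{(Y,b)\in\R^{n+1}\times\R^N:\ \partial_Yu^a+\sum_{k\leq N}b_kv_k^a\ \text{ is stable at }X\Big\}.
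\]

\begin{lemma}\label{lem:tangent}
Let $z\in S$ be good, and let $z_j\to z$ in $S$.
\begin{enumerate}
\item If $z_j'\to z$, where $z_j'\neq z_j$ lies in the same slice as $z_j$, then every limit of $(z_j'-z_j)/|z_j'-z_j|$ belongs to $T_z$.
\item If the $z_j$ are good, then every limit of vectors in $T_{z_j}$ belongs to $T_z$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $(Y,b)$ be the limit vector, and write $z_j=(X_j,a^j)$ and $z_j'=(X_j',\tilde a^j)$. For (1) consider
\[
w_j=\frac{u^{\tilde a^j}(X_j'+\cdot)-u^{a^j}(X_j+\cdot)}{|z_j'-z_j|}.
\]
Split the numerator by changing first the base point, and then the coordinates $a_1,\ldots,a_N$ one at a time. Inside $\Omega^a-X$, the first term converges to $\partial_Yu^a(X+\cdot)$, by smooth convergence of the solutions. The other terms converge to $b_kv_k^a(X+\cdot)$ almost everywhere, by $(*)$. They are bounded and caloric, so the convergence is locally uniform. Proposition~\ref{prop:growth}(1) gives $\|w_j\|_{0,r}\leq Cr^{3/2}$, and Fatou's lemma shows that $(Y,b)\in T_z$.

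For (2), the Jacobi fields of $u^{a^j}$ converge in the same way. We conclude using Proposition~\ref{prop:growth}(2).
\end{proof}

\begin{prop}\label{prop:ae}
For almost every $a\in\mathcal A$, all singular points of $u^a$ are non-degenerate, and no two of them occur at the same time.
\end{prop}
\begin{proof}
Let $z_0\in S$ be good, and take $N$ and $E$ from Proposition~\ref{prop:control} with $l=1$. Then $T_{z_0}$ meets $\{0\}\times E$ trivially, so $\dim T_{z_0}\leq N$. Let $\pi$ be the orthogonal projection onto $T_{z_0}$. By Lemma~\ref{lem:tangent}, $z_0$ has an open neighborhood $\mathcal O\subset S$ with two properties:
\begin{itemize}
\item $|z-z'|\leq2|\pi(z-z')|$ for all $z,z'\in\mathcal O$ in the same slice;
\item $\dim T_z\leq N$ for all good $z\in\mathcal O$.
\end{itemize}

By the first property, each slice $S'$ of $\mathcal O$ lies in a Lipschitz graph of dimension $N$. It therefore has an approximate tangent $N$-plane $P_z$ at $\mathcal H^N$-almost every point. Let $S''\subset S'$ be the set where $P_z$ does not exist, or does not project isomorphically onto $\R^N$. By the area formula, the projection of $S''$ to $\R^N$ has measure zero.

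Let $z=(X,a)\in S'\setminus S''$ be good. Every unit vector in $P_z$ is a limit of secant directions, so $P_z\subset T_z$ by Lemma~\ref{lem:tangent}(1). By the second property, $P_z=T_z$. Hence $T_z$ contains no vector $(Y,0)$ with $Y\neq0$, which means that $X$ is non-degenerate.

By Corollary~\ref{cor:closed}, the degenerate points of $\mathcal O$ project to a $\sigma$-compact subset of $\mathcal A$. Fubini's theorem now shows that this subset has measure zero. Countably many neighborhoods $\mathcal O$ cover all good points of $S$, and the first claim follows.

For the second, consider the set $S_2$ of $(x,x',t,a)$ with $x\neq x'$ such that $z=(x,t,a)$ and $z'=(x',t,a)$ both lie in $S$. At a point with $a$ good, take $N$ and $E$ from Proposition~\ref{prop:control} with $l=2$. By Lemma~\ref{lem:tangent}(1), limits of secant directions within slices of $S_2$ lie in
\[
\{(e,e',h,b)\in\R^{2n+1}\times\R^N:\ (e,h,b)\in T_z,\ (e',h,b)\in T_{z'}\}.
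\]
This space meets $\{0\}\times E$ trivially, so its dimension is at most $N-1$. Nearby, each slice of $S_2$ thus lies in a Lipschitz graph of dimension $N-1$, and projects to a null set in $\R^N$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mathcal G$ be the set of $\varphi\in\mathcal U$ for which the singular points in $K$ are non-degenerate and occur at distinct times. Since $\varphi^0$ and its neighborhood were arbitrary, $\mathcal G$ is dense by Proposition~\ref{prop:ae}.

Suppose that $\varphi_j\notin\mathcal G$ and $\varphi_j\to\varphi$. Along a subsequence, the solutions $u_j$ have convergent degenerate points in $K$, or convergent pairs of simultaneous singular points in $K$. By Corollary~\ref{cor:closed}, the limit solution has a degenerate point or two distinct simultaneous singular points in $K$. So $\mathcal G$ is open. For $\varphi\in\mathcal G$ the set $\Sigma\cap K$ is compact and, by the same corollary, discrete. Hence it is finite.
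\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Exhaust $\R^n\times(0,\infty)$ by compact sets, and use Baire's theorem. The statement about $s$ follows from the discussion after Theorem~\ref{thm:CPS}. If $u_0$ has compact support, then $u\leq(C-t)_+$, so the liquid disappears at a finite time $T$. No point of $\partial\Omega\cap\{t=T\}$ is regular, because $u(\cdot,T)=0$. There is therefore exactly one such point.
\end{proof}

\section{The backwards uniqueness theorem}\label{sec:backwards}
It remains to prove Theorem~\ref{thm:backwards}. This section uses only Lemma~\ref{lem:penal}, and all norms in it are those of $L^2(\R^n,dx)$.

We first define the solutions in the theorem. Extend $\zeta$ by zero, and let $\xi^\eps$ solve
\[
(\partial_t+\Delta-V^\eps)\xi^\eps=0\quad\text{on }\R^n\times[0,t_1),\qquad\xi^\eps(\cdot,t_1)=\zeta.
\]
Since $V^\eps\geq0$, we have
\begin{equation}\label{eq:xibounds}
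|\xi^\eps(\cdot,t)|\leq e^{(t_1-t)\Delta}|\zeta|,\qquad
\int_0^{t_1}\!\!\int V^\eps(\xi^\eps)^2\,dx\,dt\leq\tfrac12\|\zeta\|^2.
\end{equation}
By Lemma~\ref{lem:penal}(5), a subsequence converges locally uniformly on $\{u>0\}\cap\{0\leq t<t_1\}$, and $\xi^\eps\to0$ locally in measure on $\{u=0\}$. Call the limit $\xi$, with $\xi=0$ on $\{u=0\}$. By dominated convergence,
\begin{equation}\label{eq:strong}
\xi^\eps\to\xi\quad\text{in }L^2(\R^n\times(0,t_1)).
\end{equation}
A \emph{solution of the conjugate linearized equation} is any such limit.

\begin{proof}[Proof of Theorem~\ref{thm:backwards}]
Suppose that $\|\zeta\|=1$. Set
\[
h(t)=\|\xi^\eps(\cdot,t)\|^2,\qquad Q(t)=\int\big(|\nabla\xi^\eps|^2+V^\eps(\xi^\eps)^2\big)\,dx.
\]
Then $h'=2Q\geq0$. By Lemma~\ref{lem:penal}(2) and the Cauchy--Schwarz inequality,
\[
Q'=2\|\partial_t\xi^\eps\|^2+\int\partial_tV^\eps\,(\xi^\eps)^2\,dx\geq\frac{2Q^2}{h}.
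\]
So $\log h$ is convex wherever $h>0$, and hence $h>0$ on $[0,t_1]$. The motion of the free boundary, including all of its singularities, enters only through the term containing $\partial_tV^\eps$.

Next we bound $h$ from below near $t_1$, uniformly in $\eps$. Choose $\zeta'\in C_c^\infty(\Omega_{t_1})$ with $\|\zeta'\|=1$ and $\int\zeta\zeta'\,dx\geq\frac34$. As the slices of $\Omega$ decrease, $V^\eps=0$ on $\operatorname{supp}\zeta'\times[0,t_1]$ for small $\eps$. Therefore
\[
\Big|\frac d{dt}\int\xi^\eps\zeta'\,dx\Big|\leq\|\Delta\zeta'\|.
\]
So there is an $\eta\in(0,t_1)$, independent of $\eps$, with $h(t_1-\eta)\geq\frac14$. Since $h(t_1)=1$, convexity of $\log h$ gives
\[
h(t)\geq h(0)\geq4^{-t_1/\eta}\qquad\text{for all }t\in[0,t_1].
\]

By \eqref{eq:strong}, the same lower bound holds for $\|\xi(\cdot,t)\|^2$ at almost every $t$. As $t\to0$ we have $\xi(x,t)\to\xi(x,0)$ for every $x$. This follows from continuity if $x\in\Omega_0$, and both sides vanish otherwise. With the first bound in \eqref{eq:xibounds}, we conclude that $\xi(\cdot,0)$ is not identically zero on $\Omega_0$.

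Finally, $\xi(\cdot,0)$ is real analytic in $\Omega_0$, because $\xi$ solves the backwards heat equation in $\Omega$. Since $\Omega_0$ is connected, $\xi(\cdot,0)$ cannot vanish on a ball.
\end{proof}

\end{document}
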